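# The Askey–Wilson bispectral problem and the q-Krall problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the q-analogue of the Duistermaat–Grünbaum theorem. A second-order q-difference operator with rational coefficients is bispectral, with a dual operator of arbitrary order, if and only if, up to a monomial change of variable, it is a Darboux transform of the Askey–Wilson operator or of its confluent form. We deduce a classification of bispectral tridiagonal matrices, and of the orthogonal polynomials that are eigenfunctions of a q-difference operator.

## 1. Introduction

Duistermaat and Grünbaum [DG] found all Schrödinger operators whose eigenfunctions satisfy a differential equation, of any order, in the spectral parameter. The analogue at the top of the Askey scheme is the *Askey–Wilson bispectral problem* [GH2, HI]. It asks for all doubly infinite tridiagonal matrices having eigenfunctions, with eigenvalue $w+1/w$, that are also eigenfunctions of a $q$-difference operator in $w$. The *$q$-Krall problem* is the same question for orthogonal polynomials.

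The best previous results are these.

- Grünbaum and Haine [GH1, GH2] solved both problems when the operator in $w$ has order two.
- Haine and Iliev [HI] and Iliev [I] constructed solutions of higher order by Darboux transformations. Completeness was left open: [HI] says that it "can only be pure speculation at this point".
- Van Diejen and Kirillov [vDK] identified a discrete family of Askey–Wilson functions with Toda solitons.
- Castillo and Shapiro [CS] recently solved Krall's problem for *differential* operators.

To my knowledge, no classification in arbitrary order was known for $q$-difference operators. We give one.

Throughout, $q\in\mathbb C^*$ is not a root of unity, $T$ is the shift $z\mapsto qz$, and $S$ is the shift $w\mapsto qw$. Let $\mathcal D=\mathbb C(z)[T^{\pm1}]$; this ring has no zero divisors. A gauge automorphism $T\mapsto a(z)T$ brings every three-term operator to the form
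$$L=T+b(z)+u(z)T^{-1},\qquad u\neq0 .$$
We say that $L$ has **Askey–Wilson type** in the following two cases.

**Type I.** For a constant $\gamma$ and a nonzero polynomial $\pi$ of degree at most 4,
$$b=\gamma-A(z)-A(1/z),\qquad u=A(z/q)A(1/z),\qquad A=\frac{\pi(z)}{(1-z^2)(1-qz^2)}.$$
This is the Askey–Wilson operator $A(z)(T-1)+A(1/z)(T^{-1}-1)+\gamma$ in our gauge.

**Type II.** For constants $\alpha_i,\mu_i,\theta$,
$$b=\alpha_0+\alpha_1z-(1+q^{-1})\theta z^2,\qquad u=\mu_0+\mu_1z+\mu_2z^2-q^{-2}\theta\alpha_1z^3+q^{-3}\theta^2z^4 .$$
Generically this is the recurrence operator of the continuous dual $q$-Hahn polynomials, up to normalization.

Operators $L,\tilde L$ are **Darboux transforms** of each other if $\tilde LQ=QL$ for some $0\ne Q\in\mathcal D$. By Lemma 5, this is the usual exchange of factors $h(L)=PQ$, $h(\tilde L)=QP$.

Let $\mathsf e$ be a symbol with $T\mathsf e=w\mathsf e$ and $S\mathsf e=z\mathsf e$. In the next theorem, $\Psi$ is a meromorphic function of $(z,w)$ or a formal series in $\mathsf e\,\mathbb C(w)((z^{\pm1}))$.

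**Theorem 1.** *The following are equivalent.*

*(a) There are nonconstant rational functions $x(w),\lambda(z)$, a finite sum $B=\sum B_j(w)S^j$, and $\Psi\ne0$ with $L\Psi=x\Psi$ and $B\Psi=\lambda\Psi$.*

*(b) For some nonconstant $\lambda\in\mathbb C(z)$, the operators $L^i\lambda L^j$ $(i,j\ge0)$ are linearly dependent over $\mathbb C$.*

*(c) For some $c\neq0$ and integer $k\ne0$, the operator $L$ is a Darboux transform, over $\mathbb C(Z)$, of an operator of Askey–Wilson type in the variable $Z=cz^k$ with base $q^k$.*

The next theorem assumes no rationality. Let $(Jy)_n=y_{n+1}+b_ny_n+u_ny_{n-1}$ for $n\in\mathbb Z$, with all $u_n\neq0$.

**Theorem 2.** *Suppose that $J\Psi=(w+1/w)\Psi$ and $\sum_jB_j(w)\Psi_n(q^jw)=\lambda_n\Psi_n(w)$. Here the sum is finite, the meromorphic functions $\Psi_n$ are linearly independent, and $\lambda_n$ is nonconstant. Then*
$$b_n=b(q^n),\qquad u_n=u(q^n)\qquad\text{for all but finitely many }n,$$
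*where $L$ satisfies (c) and tends to $T+T^{-1}$ at $z=0$ or $z=\infty$.*

*Conversely, if $|q|\ne1$, every such $L$ with $b,u,1/u$ finite on $q^{\mathbb Z}$ gives a solution.*

Now fix $\kappa\in\mathbb C$ and put $x=w+\kappa/w$. Monic orthogonal polynomials $p_n(x)$ are **$q$-Krall** if $Bp_n=\lambda_np_n$, with $B\in\mathbb C(w)[S^{\pm1}]$ and $\lambda_n$ nonconstant. Positivity is not assumed.

Monic polynomials $y_n$ of consecutive degrees, defined for large $n$, are **$q$-classical** if:

- they satisfy the recurrence given by an operator of Askey–Wilson type at $z=cq^n$;
- they are eigenfunctions of a nonscalar operator $B_1S+B_0+B_{-1}S^{-1}$ that preserves $\mathbb C[x]$ and does not raise degrees.

The latter are the operators of Askey–Wilson ($\kappa\ne0$) and Hahn ($\kappa=0$). So these are the polynomials of the $q$-Askey scheme, with complex parameters.

**Theorem 3.** *(i) For every $q$-Krall sequence there are $k\neq0$, a $q^k$-classical sequence $y$, a polynomial $h\ne0$ and finitely many rational functions $c_j$ such that*
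$$h(x)p_n(x)=\sum_jc_j(q^{kn})\,y_{n+j}(x)\qquad(n\gg0).\tag{1}$$

*(ii) Conversely, let $p_n$ be monic orthogonal polynomials satisfying (1). For large $n$ their recurrence is given by an operator $L$ at $z=q^n$. They are $q$-Krall, except possibly when $\kappa\ne0$ and $L$ is a Darboux transform of $T+\kappa T^{-1}$. In that case*
$$p_n=\varphi(q^n,w)\,w^n+\varphi(q^n,\kappa/w)\,(\kappa/w)^n\qquad(n\gg0)\tag{2}$$
*with $\varphi$ rational, and they are $q$-Krall if and only if $w^j\varphi(z,\kappa/w)/\varphi(q^{-j}/z,w)$ is independent of $w$ for some integer $j$.*

We do not enumerate the factorizations $h(L)=PQ$, or the finitely many exceptional entries allowed in Theorem 2.

The main new step is in §4. At a genuine pole, the left and right continued fractions of $L$ are equivalent under $GL_2(\mathbb C[x])$. Serret's theorem then forces the symmetry $z\mapsto c/z$ of the Askey–Wilson operator. A degree count on a rank two vector bundle produces the Darboux transformation.

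Condition (b) generalizes the ad-conditions of [DG, GH1]. The use of lattices for difference equations is in the spirit of [AB, R]. The converse in §7 follows the method of [BHY, GY, HI].

## 2. Preliminaries

Write $f_\pm(z)=f(q^{\pm1}z)$. We call $L$ *bounded* at $0$ or $\infty$ if $b,u$ are regular there. The substitution $(z,q)\mapsto(1/z,1/q)$ exchanges these two ends.

Let $K=\mathbb C(x)$. Let $M$ be the $K(z)[T^{\pm1}]$-module generated by $\psi$ with the relation $L\psi=x\psi$. Put $\psi_n=T^n\psi$. Any two consecutive $\psi_n$ form a basis over $K(z)$.

No nonzero $X\in\mathcal D$ kills $\psi$. Otherwise $\mathcal D\psi$ would be finite-dimensional over $\mathbb C(z)$, although it contains all $x^n\psi$. The same argument applies to the $\Psi$ of Theorem 1(a).

**Lemma 4.** *Let $x=w+\kappa/w$. If $M\otimes_K\mathbb C(w)$ is reducible, then $\kappa\ne0$ and $LP=P(T+\kappa T^{-1})$ for some $0\ne P\in\mathcal D$. In particular, $M$ is irreducible.*

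*Proof.* A one-dimensional quotient gives a solution $\rho\in\mathbb C(z,w)$ of
$$\rho+b+u/\rho_-=x.\tag{3}$$
As functions of $w$, away from $0$ and $\infty$, the poles of $\rho$ are exactly the zeros of $\rho_-$, with multiplicity. So $\rho=c(z)w^j\varphi_+/\varphi$ with $\varphi\in\mathbb C(z)[w]$ monic.

At $w=\infty$, equation (3) gives $j=\pm1$, and $c=1$ if $j=1$. At $w=0$, exactly one of $\rho$ and $1/\rho_-$ has a pole, so $\kappa\neq0$. Replacing $w$ by $\kappa/w$, we may assume $j=1$. Then $L(\varphi\mathsf e)=x\varphi\mathsf e$, and $P=\varphi(z,T)$ works. ∎

**Lemma 5.** *Suppose $\tilde LQ=QL$ with $Q\ne0$. Then $\tilde M\cong M$, and $\tilde u/u=\tau_+/\tau$ for some $\tau\in\mathbb C(z)$. There are $P\in\mathcal D$ and a polynomial $h\ne0$ with $PQ=h(L)$, $QP=h(\tilde L)$ and $LP=P\tilde L$.*

*Proof.* The vector $\xi=Q\psi$ satisfies $\tilde L\xi=x\xi$ and generates $M$. So $\xi\wedge T^{-1}\xi=f\,\psi_0\wedge\psi_{-1}$ with $0\neq f\in\mathbb C(z)[x]$. Applying $T$ gives $f_+/f=\tilde u/u$, whence $f=\tau(z)h(x)$. Cramer's rule gives $h(x)\psi=P\xi$ with $P\in\mathcal D$. Thus $PQ=h(L)$, and the other identities follow by cancelling $Q$. ∎

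For $\Phi=\sum c_{ij}y^ix^j\in\mathbb C[y,x]$, put $\Phi\cdot X=\sum c_{ij}L^iXL^j$. Define
$$\mathcal A(L)=\{X\in\mathcal D:\ \Phi\cdot X=0\text{ for some }\Phi\neq0\}.$$
Condition (b) says that $\mathcal A(L)$ contains a nonconstant function. Factors of $\Phi$ that depend on only one variable can be cancelled, and we do so.

**Lemma 6.** *$\mathcal A(L)$ is an algebra, and every function in it is a Laurent polynomial.*

*Proof.* Suppose $\Phi\cdot X=\Phi'\cdot X'=0$. Then $\Phi\Phi'$ kills $X+X'$. The nonzero resultant in $t$ of $\Phi(y,t)$ and $\Phi'(t,x)$ kills $XX'$.

If $\Phi\cdot\lambda=0$, the highest power of $T$ gives $\sum_{i+j=\deg\Phi}c_{ij}\lambda(q^iz)=0$. So the Laurent expansion of $\lambda$ at $0$ has finitely many terms. ∎

**Proof of (a)⇒(b).** Choose $\Phi\ne0$ with $\Phi(x(q^jw),x(w))=0$ whenever $B_j\neq0$. Then
$$(\Phi\cdot\lambda)\Psi=\sum_jB_j\,\Phi(x(q^jw),x(w))\,S^j\Psi=0,\tag{4}$$
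so $\Phi\cdot\lambda=0$. ∎

When $x=w+\kappa/w$ and $B$ involves only $|j|\le r$, we can take the polynomial $\Phi_r$ defined by
$$\Phi_r(y,x(w))=\prod_{|j|\le r}\bigl(y-x(q^jw)\bigr).$$

Call $L$ *primitive* if there is no $k>1$ with $b,u\in\mathbb C(z^k)$. Every $L$ with nonconstant coefficients is primitive in some variable $z^k$. Condition (b) descends to that variable: replace $\lambda$ by a nonconstant elementary symmetric function of the $\lambda(\epsilon z)$, $\epsilon^k=1$.

## 3. Summability

Equation (3) has a unique solution $\rho\in x+\mathbb C(z)[[1/x]]$, obtained by iterating $\rho=x-b-u/\rho_-$. Call $L$ **summable** if every coefficient of $\log(\rho/x)$ has the form $\text{const}+f_+-f$ with $f\in\mathbb C(z)$. Equivalently,
$$\rho=\omega\,g_+/g,\qquad\omega\in x+\mathbb C[[1/x]],\qquad g\in1+x^{-1}\mathbb C(z)[[1/x]].\tag{5}$$

The expansions of $f_+-f$ at $0$ and $\infty$ have no constant term. So $\omega$ is unique. If $L$ is bounded at $0$, then $\omega=\rho|_{z=0}$ and
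$$x=\omega+b(0)+u(0)/\omega.\tag{6}$$
The same holds at $\infty$.

Let $\chi$ be a symbol with $T\chi=\rho\chi$, so that $L\chi=x\chi$. If $\tilde LQ=QL$, then $Q\chi=f\chi$, where $f$ has constant leading coefficient in $x$, and $\tilde\rho=\rho f_+/f$. So summability and $\omega$ are Darboux invariants. Summability descends to the primitive variable by averaging over roots of unity.

**Proposition 7.** *Condition (b) implies summability.*

*Proof.* Let $\ell$ be any linear functional on $\mathbb C(z)$ that kills the constants and all $f_+-f$. Apply it coefficientwise, and put $H(x)=\ell(\log(\rho/x))\in x^{-1}\mathbb C[[1/x]]$. We must show that $H=0$.

Let $\mathbb F$ be the algebraically closed field of Puiseux series in $1/x$ over $\mathbb C$. The operator $L$ acts $\mathbb F$-linearly on the vectors $f\chi$, where $f$ is a Puiseux series over $\mathbb C(z)$. We have $\Phi(L,x)\lambda\chi=0$, and $\lambda\chi\notin\mathbb F\chi$. By the Jordan form, there is $f\notin\mathbb F$ of one of the following two kinds.

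*First kind: $L(f\chi)=x'f\chi$ with $x'\in\mathbb F$.* Then $\rho f_+/f$ solves (3) with $x'$ in place of $x$. If $a(z)$ is the leading coefficient of $f$, then $x'=\gamma x+\cdots$ with $\gamma=a_+/a$. So $\gamma$ is constant, and therefore lies in $q^{\mathbb Z}$.

By uniqueness, $\rho f_+/f=\rho(z,x')$. Hence $x'\ne x$ and $H(x')=H(x)$. If $H\neq0$, leading terms show that $\gamma$ is a root of unity, so $\gamma=1$. But then $H(x')-H(x)$ has the same leading term as $(x'-x)H'(x)\ne0$, a contradiction.

*Second kind: $(L-x)(f\chi)=\chi$.* Then $y=f_+-f$ solves $\rho y-(u/\rho_-)y_-=1$. This equation has at most one solution, by comparison of degrees in $x$. Differentiating (3) shows that $\partial_x\log\rho$ is a solution. Applying $\ell$ gives $H'=0$. ∎

## 4. A pole forces a reflection symmetry

Fix $\zeta\in\mathbb C^*$. Put $z=\zeta\exp\varepsilon$ and $R=\mathbb C[[\varepsilon]]$. In this section, write $f_j=f(q^jz)$ for $f=b,u,\rho,g$. The integer
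$$d=\sum_j\operatorname{ord}_\varepsilon u_j$$
depends only on the orbit $\zeta q^{\mathbb Z}$. We consider only intervals $[l,n]$ so large that $b_j\in R$ and $u_j\in R^\times$ for $j\le l$ and for $j\ge n$.

Let $D_{l,n}$ be the characteristic polynomial of the truncation of $L$ to $[l,n]$. Thus $D_{l,l-1}=1$, $D_{l,l}=x-b_l$, and $D_{l,n}=(x-b_n)D_{l,n-1}-u_nD_{l,n-2}$. By induction,
$$\binom{\psi_{n+1}}{\psi_n}=\mathbf D\binom{\psi_l}{-u_l\psi_{l-1}},\qquad
\mathbf D=\begin{pmatrix}D_{l,n}&D_{l+1,n}\\ D_{l,n-1}&D_{l+1,n-1}\end{pmatrix},\qquad\det\mathbf D=-u_{l+1}\cdots u_n.\tag{7}$$
The order $r\ge0$ of the pole of $\mathbf D$ at $\varepsilon=0$ does not depend on the interval. Call the orbit **ordinary** if $r=0$, and **polar** otherwise.

**Proposition 8.** *Let $L$ be summable and the orbit polar. Then $r=1$ and $d=-2$. There is $c\in\zeta^2q^{\mathbb Z}$ such that*
$$b(c/z)=b(z),\qquad u(qc/z)=u(z).\tag{8}$$
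*Whenever $q^{l+n}\zeta^2=c$, the residue of $\mathbf D$ is a constant antisymmetric matrix.*

We use Serret's theorem for power series (see [S]): if two irrational elements of $\mathbb C((1/x))$ are related by a Möbius transformation in $GL_2(\mathbb C[x])$, then some complete quotient of the first continued fraction is a constant multiple of some complete quotient of the second. It suffices to check this on the generators $m\mapsto1/m$ and $m\mapsto am+f(x)$.

*Proof.* **Step 1: a regular Casoratian.** Define continued fractions in $x^{-1}R[[1/x]]$ by
$$m_n^+=\frac{u_{n+1}}{x-b_{n+1}-m^+_{n+1}},\qquad m_l^-=\frac{u_l}{x-b_{l-1}-m^-_{l-1}}=\frac{u_l}{\rho_{l-1}}.$$
Put $W=(1,-m_n^+)\,\mathbf D\,(1,-m_l^-)^t$. Applying (7) to the solution with ratios $\rho_j$, and then (5), gives
$$W=\rho_l\cdots\rho_{n-1}(\rho_n-m_n^+)=\omega^{n-l}\,\frac{g_n}{g_l}\,(\rho_n-m_n^+).$$
So any fixed number of leading coefficients of $x^{l-n-1}W$ lie in $R$ once $l\ll0\ll n$.

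Enlarging the interval by one step multiplies $W$ by $\rho_{l-1}$ or by $u_{n+1}/m^+_n$. Both factors lie in $x+R[[1/x]]$. Hence $W\in R((1/x))$ for every interval.

**Step 2: the reflection.** Write $\mathbf D=\varepsilon^{-r}(\mathbf D_0+\varepsilon\mathbf D_1+\cdots)$. Since $r>0$, at $\varepsilon=0$ we have
$$(1,-m_n^+)\,\mathbf D_0\,(1,-m_l^-)^t=0.\tag{9}$$
Both continued fractions are infinite at $\varepsilon=0$, so they do not lie in $\mathbb C(x)$. Hence $\mathbf D_0$ cannot have rank one. By (7), $\det\mathbf D_0\in\mathbb C^*$ and $d=-2r$.

Serret's theorem now shows that, after enlarging the interval, $m_n^+$ is a constant multiple of $m_l^-$ at $\varepsilon=0$. Comparing the fractions gives $b_{n+j}=b_{l-j}$ and $u_{n+j+1}=u_{l-j}$ at $\varepsilon=0$, for all $j\ge1$. Since $b,u$ are rational, (8) holds with $c=q^{l+n}\zeta^2$.

**Step 3: $r$ is odd.** Take any interval with $q^{l+n}\zeta^2=c$, and put $m=m_n^+$. By (8),
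$$\mathbf D(-\varepsilon)=\mathbf D(\varepsilon)^t,\qquad m^-_l(\varepsilon)=m(-\varepsilon).$$
If $r$ were even, $\mathbf D_0$ would be symmetric. Then (9) would be a quadratic equation for $m|_{\varepsilon=0}$ with constant nonzero discriminant, making it rational. So $r$ is odd and $\mathbf D_0$ is antisymmetric. It is constant because its determinant is.

**Step 4: $r=1$.** Suppose $r\ge3$. A dot denotes $\partial_\varepsilon$, and differentiated identities are evaluated at $\varepsilon=0$. The coefficient of $\varepsilon^{1-r}$ in $W$ vanishes. This gives
$$\dot m=\alpha+\beta m+\gamma m^2,\qquad\alpha,\beta,\gamma\in\mathbb C[x].$$

For $j\ge n$, define a solution of the recurrence by $\phi_n=1$ and $\phi_{j+1}=m_j^+\phi_j$. Then $\phi_j=U_jm-V_j$, where $U_j,V_j\in R[x]$ solve the recurrence and $U_n=0$, $U_{n+1}=1$. For $j>n$, the polynomial $U_j$ is monic of degree $j-n-1$, and
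$$\phi_j=h_jx^{n-j}+\cdots,\qquad h_j=u_{n+1}\cdots u_j=U_{j+1}\phi_j-U_j\phi_{j+1}.$$
Let res denote the coefficient of $x^{-1}$. Then $h_j=\operatorname{res}(U_j^2m)$, and $\operatorname{res}(\dot U_jU_jm)=\operatorname{res}(\dot U_j\phi_j)=0$. So $\dot h_j=\operatorname{res}(U_j^2\dot m)$. Modulo polynomials,
$$U_j^2\dot m\equiv(\beta+2\gamma m)U_j\phi_j-\gamma\phi_j^2.$$
The last term has no residue for large $j$. Therefore
$$\frac{\dot h_j}{h_j}=\operatorname{res}\frac{\beta+2\gamma m}{U_{j+1}/U_j-m_j^+}\qquad(j\gg0).$$
Here $U_{j+1}/U_j$ is a truncation, of growing length, of the continued fraction for $\rho_j$. The residue involves only a fixed number of coefficients. So it equals $f(q^j\zeta)$ for large $j$, with one rational function $f$.

Since $h_j/h_{j-1}=u_j$, we obtain $zu'/u=f-f_-$ identically. Summing the residues of $u'\,dz/u$ over the orbit gives $d=0$. This contradicts $d=-2r$. ∎

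## 5. The ends

For $\zeta\in\mathbb P^1(\mathbb C)$, let $\mathcal O_\zeta\subset K(z)$ be the local ring. A *lattice at $\zeta$* is a free $\mathcal O_\zeta$-submodule of $M$ of rank two. Its *fibre* is its reduction modulo the maximal ideal. Angle brackets denote generators. The degree of a rational function is its order of growth at $\infty$.

**Proposition 9.** *(i) $L$ is bounded at $\infty$ if and only if some lattice $E$ at $\infty$ satisfies $TE\subset E$. So boundedness is a Darboux invariant.*

*(ii) If a function in $\mathcal A(L)$ has a pole at $\infty$, then $L$ is bounded there.*

*(iii) If $L$ is primitive and satisfies (b), it has the following property.*

> **(G)** *Either $\deg b\le1$ and $\deg u\le2$; or $\deg u=4$ and some lattice $E$ at $\infty$ satisfies $(T-\theta z^2)E\subset zE$ with $\theta\in\mathbb C^*$.*

*Proof.* If $L$ is bounded, then $\langle\psi_0,\psi_{-1}\rangle$ is $T$-stable and (G) holds. So assume $\nu=\max(\deg b,\frac12\deg u)>0$. Let $b_\infty,u_\infty$ be the coefficients of $z^\nu$ in $b$ and of $z^{2\nu}$ in $u$. Choose a nonzero root $\theta$ of
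$$I(y)=y+b_\infty+q^\nu u_\infty/y .$$

Let $\mathcal R=\bar K((t))$, where $t=1/z$ if $\nu\in\mathbb Z$ and $t=z^{-1/2}$ otherwise. Use the valuation $v(z^{-n})=n$. Let $\mathcal D$ act on $\mathcal R$, with $T$ acting as $f\mapsto\theta z^\nu f(qz)$. For every $x'\in\bar K$,
$$(L-x')z^{-n}=\bigl(I(\theta q^{-n})+O(t)\bigr)z^{\nu-n}.\tag{10}$$
There are one or two *exponents*, meaning values $n$ of $v$ with $I(\theta q^{-n})=0$. Starting from the largest, we can solve $(L-x')f=0$ recursively. For $x'=x$ this gives a nonzero homomorphism $M\to\mathcal R$. Since $T$ lowers valuations in $\mathcal R$, no lattice is $T$-stable. This proves (i).

Let $\lambda\in\mathcal A(L)$ be a nonconstant function, with $\Phi\cdot\lambda=0$. Let $V\neq0$ be the sum of the generalized eigenspaces of $L$ in $\mathcal R$ for eigenvalues in $\bar K\setminus\mathbb C$.

If $(L-x')^jf=0$, then $\Phi(L,x')^j\lambda f=0$, by induction on $j$. For $x'\notin\mathbb C$, the polynomial $\Phi(\cdot,x')$ has no root in $\mathbb C$, because $\Phi$ has no one-variable factors. So $\lambda V\subset V$.

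By (10), every valuation occurring in $V$ has the form $n+j\nu$, with $n$ an exponent and $j\ge0$ an integer. These valuations are bounded below, so $\lambda$ has no pole at $\infty$. This proves (ii).

For (iii), subtract a constant so that $v(\lambda)=N>0$. Let $V'$ be the $\bar K((\lambda))$-span of $V$. It is finite-dimensional over that field, and it is the closure of $V[1/\lambda]$. The classes modulo $\nu$ met by $v(V)$ are permuted by adding $N$. So $v(V')$ meets the same classes, of which there are at most two.

Put $a^\pm=\lambda_\pm/\lambda=q^{\mp N}+O(t)$. Linear combinations of the operators $\lambda^{-j}L\lambda^j$, $j\ge0$, show that
$$\bigl(p(a^+)\,T+p(1)\,b+p(a^-)\,uT^{-1}\bigr)V\subset V'$$
for every polynomial $p$. The Taylor expansions of $p$ at $q^{-N},1,q^N$ can be prescribed independently to any order. Passing to limits, we find that $b$, $(a^+)^{-j}T$ and $(a^-)^{-j}uT^{-1}$ map $V$ into $V'$ for all $j\geq0$. Hence $b$, $T$ and $uT^{-1}$ preserve $V'$.

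By finite-dimensionality, $\Sigma=\{f\in\mathbb C(z):fV'\subset V'\}$ is a field. It contains $\lambda$, $b$ and $u=(uT^{-1})T$. So $T^{-1}$ also preserves $V'$, and $\Sigma$ is invariant under $z\mapsto q^{\pm1}z$.

By Lüroth's theorem, $\Sigma=\mathbb C(y)$ with $y(\infty)=\infty$. Then $y_+$ is an affine function of $y$. Expansion at $\infty$ gives $y=cz^k+\text{const}$, and primitivity gives $k=1$. So $v(V')$ is invariant under adding 1. It follows that $2\in\nu\mathbb Z$, that is, $\nu\le1$ or $\nu=2$.

Suppose $\nu=2$. Then there are two exponents $n_1<n_2$ of opposite parity, so $u_\infty\ne0$. Both parities occur in $v(V)$. Applying a power of $L$, we get $n_1\in v(V)$.

Solving $(L-x')f=0$ from valuation $n_1$ meets a single obstruction, a polynomial in $x'$ over $\mathbb C$. If this polynomial were nonzero, each eigenspace in $V$ would be spanned by one vector of valuation $n_2$. Since $L-x'$ maps $\{v\ge n_2+2\}$ onto $\{v\ge n_2\}$, all of $V$ would then lie in $\{v\ge n_2\}$. This is a contradiction.

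So $Lf=xf$ has two solutions in $K((1/z))$ with different valuations. They identify $M\otimes K((1/z))$ with $K((1/z))^2$. The preimage of $K[[1/z]]^2$ is the required lattice. ∎

## 6. Construction of the Darboux transformation

**Proposition 10.** *Let $L$ be primitive, summable and bounded at $0$, with property (G). Then $L$ is a Darboux transform of an operator of type II if it has no polar orbit, and of type I otherwise.*

This proves **(b)⇒(c)**. Indeed, constant coefficient operators have type II. Otherwise, pass to the primitive variable, and invert it if necessary so that $\lambda$ has a pole at $0$. Propositions 7 and 9 supply the hypotheses.

### 6.1. Bundles

Consider a family of lattices $E_\zeta$, $\zeta\in\mathbb P^1(\mathbb C)$, almost all equal to $\langle\psi_0,\psi_{-1}\rangle$. Using that standard lattice at all other closed points, we get a rank two vector bundle $E$ on $\mathbb P^1_K$. If $\deg E=-1$, it has a nonzero section by Riemann–Roch.

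The coordinates of a section $\xi$ have poles only at complex points. So, after multiplication by a polynomial in $x$, we have $\xi=Q\psi$ with $Q\in\mathcal D$. An equation $\tilde L\xi=x\xi$ then gives $\tilde LQ=QL$.

For $\zeta\in\mathbb C^*$, let $E_\zeta^\pm=\langle\psi_n,\psi_{n-1}\rangle$ for $\pm n\gg0$. Then $TE_{q\zeta}^\pm=E_\zeta^\pm$. Choose the lattices at finite points as follows.

- **Ordinary orbits.** The entry $D_{l,n}$ is monic in $x$, hence a unit of $\mathcal O_\zeta$. By (7), $E^+_\zeta\subset E^-_\zeta$ with cyclic quotient of length $d$. Let $E_\zeta$ be the intermediate lattice of colength $j(\zeta)$ in $E_\zeta^-$. Here $n\mapsto j(q^n\zeta)$ is any nondecreasing function going from $0$ to $d$.
- **Polar orbits.** Here $E_\zeta^+=(z-\zeta)^{-1}E_\zeta^-$. Mark a point $\zeta$ of the orbit. At $q^n\zeta$, use $E^+$ for $n>0$ and $E^-$ for $n\le0$.
- **The origin.** Use $E_0=\langle\psi_0,\psi_{-1}\rangle$. If $u(0)=0$, also allow $\langle\psi_0,z\psi_{-1}\rangle$. Both are preserved by $T$ and by $uT^{-1}$. The trace of $T$ on the fibre is $x-b(0)$.

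These lattices are standard almost everywhere, and
$$TE_{q\zeta}=(z-\zeta)^{-1}E_\zeta\ \text{ at marked points},\qquad TE_{q\zeta}\subset E_\zeta\ \text{ at all other finite points}.\tag{11}$$

### 6.2. No polar orbit

Choose $E_\infty$ with $(T-\theta z^2)E_\infty\subset zE_\infty$. In the first alternative of (G), take $\theta=0$ and $E_\infty=\langle\psi_0,z\psi_{-1}\rangle$. If also $\deg u\le1$, we may take $\langle\psi_0,\psi_{-1}\rangle$ instead. For both choices, the trace of $z^{-1}T$ on the fibre lies in $\mathbb C$.

Multiplying $E_\infty$ by $z^j$ preserves these properties, with $\theta$ replaced by $q^j\theta$, and changes $\deg E$ by $2j$. We can also change $\deg E$ by one:

- on an orbit with $d>0$, if there is one;
- at $0$, if $u(0)=0$;
- otherwise at $\infty$, because then $\deg u=0$.

So arrange $\deg E=-1$, and take a section $\xi\ne0$. Put $\xi'=z^{-1}(T-\theta z^2)\xi$.

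The element $\eta=T\xi\wedge\xi=z\xi'\wedge\xi$ is nonzero by Lemma 4. It is a section of $(\det E)(\infty)$, which has degree zero, so it has no zeros. Hence $\xi,T\xi$ is a basis at every finite point, and $\xi,\xi'$ is a basis at $\infty$.

By (11), $T^2\xi=\beta T\xi-\gamma\xi$ with $\beta,\gamma\in K[z]$ and $\beta(0)=x-b(0)$. The function $\eta/(\psi_0\wedge\psi_{-1})$ has zeros and poles only at complex points. So $\gamma=T\eta/\eta$ lies in $\mathbb C[z]$. Next,
$$T\xi'=(qz)^{-1}\bigl[(\beta-q^2\theta z^2)(\theta z^2\xi+z\xi')-\gamma\xi\bigr].$$
The condition at $\infty$ therefore gives
$$\beta=x-b(0)+\beta_1z+(q+q^2)\theta z^2,\qquad\gamma=q\theta^2z^4+\theta\beta_1z^3+O(z^2).$$
If $\theta\ne0$, the second formula shows that $\beta_1\in\mathbb C$. If $\theta=0$, then $\beta_1/q$ is the trace of $z^{-1}T$ at $\infty$, so again $\beta_1\in\mathbb C$.

Put $\tilde b(qz)=x-\beta(z)$ and $\tilde u(qz)=\gamma(z)$. Then $\tilde L\xi=x\xi$, and $\tilde L$ has type II.

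### 6.3. At least one polar orbit

Two different reflections (8) would make $b,u$ invariant under a nontrivial dilation, contradicting primitivity. So $c$ is unique, and we rescale $z$ to make $c=1$. Each polar orbit now contains exactly one root of $\Delta=(1-z^2)(1-qz^2)$. Mark that root.

**The involution.** The involution $\iota:z\mapsto1/z,\ T\mapsto uT^{-1}$ of $\mathcal D$ fixes $L$. It induces a semilinear involution $s$ of $M$ with $s\psi=\psi$. Each $s\psi_n$ is proportional to $\psi_{-n}$. So, up to scalar factors, $s$ maps $E^\pm_\zeta$ to $E^\mp_{1/\zeta}$ and reverses the chain of intermediate lattices.

At a marked point $\zeta$, consider the reflection fixing it: $s$ if $\zeta^2=1$, and $Ts$ if $q\zeta^2=1$. Rescale it so that it preserves $E_\zeta$. Then:

> (∗) At a marked point, this reflection acts on the fibre as a scalar.

Indeed, let $q^{l+n}\zeta^2=1$ with $l\ll0$. The reflection sends $\psi_l$ to a multiple of $\psi_n$. By (7) and Proposition 8, $(z-\zeta)\psi_n$ is a nonzero multiple of $\psi_l$ in the fibre. So every such $\psi_l$ is an eigenvector. Three consecutive ones are pairwise independent, which proves (∗).

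**An invariant section.** Choose the functions $j$ so that $j(1/\zeta)=d-j(\zeta)$. This is possible on an ordinary orbit equal to its inverse, because $d$ is even there by (8).

Multiply the lattices $E_\zeta$ by scalars to get an $s$-invariant bundle $F$, with $F_\infty=sF_0$. Multiplying $F_{\pm1}$ by $z\mp1$ changes the sign of $s$ on that fibre. So we may assume that its $(-1)$-eigenspace has dimension at most one. By (∗), this dimension is zero if the point is marked.

Let $n_-$ be the sum of these two dimensions, and let $p$ be the number of marked points among $\pm1$. Then $n_-\le2-p$. The invariant local sections of $F$ form a rank two bundle on the quotient line, of degree $(\deg F-n_-)/2$.

We can make this degree $-1$. Rescaling $F_0$ and $F_\infty$ changes it by any even number. To change its parity, note that the sum of $d$ over all orbits is $-2\operatorname{ord}_0u$. Since a polar orbit exists, either $u(0)=0$ or some orbit has $d>0$.

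- If $u(0)=0$, use the other choice of $E_0$.
- If $d>0$, take $j$ with values only $0$ and $d$, except for $d/2$ at $\pm1$. Lower $j$ by one at the first point where it equals $d$, and raise it by one at the inverse point. Monotonicity is preserved, since $d\geq2$ on a self-inverse orbit.

So we may assume that $\deg F=n_--2$, and that $F$ has an invariant section $\xi_F\neq0$.

Choose $t\in\mathbb C(z)$ with $E_\zeta=tF_\zeta$ at all finite points. Put $E_\infty=tF_\infty$, $\xi=t\xi_F$ and $\tilde s=tst^{-1}$. With $f=t(z)/t(1/z)$, we have
$$\tilde sT\tilde s=\tilde uT^{-1},\qquad\tilde u=u\,f(z)f(q/z)=uf/f_-,\qquad\tilde u(q/z)=\tilde u(z).$$
Since $\tilde uT^{-1}$ preserves $E_0$, the operator $T$ preserves $E_\infty$.

**The degree count.** By (11), $T\xi$ has at most simple poles, all at marked points. If $\zeta$ is marked and $q\zeta^2=1$, the residue of $T\xi=T\tilde s\xi$ is a multiple of $\xi$, by (∗).

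So the nonzero section $\eta=T\xi\wedge\xi$ of $\det E$ has at most simple poles, and only at the $p$ marked points among $\pm1$. But $\deg E+p=n_--2+p\le0$. Therefore $n_-=2-p$, and $\eta$ has exactly these poles and no zeros. In particular, $\xi$ vanishes nowhere.

It follows that $\tilde s\eta=\pm\eta$. We read off the sign at $z=1$. If $1$ is marked, $\tilde s$ is trivial on the fibre and $\eta$ has a simple pole. Otherwise $\eta$ is regular and $\tilde s$ has determinant $-1$ on the fibre. In both cases $\tilde s\eta=-\eta$. This means that
$$T\xi+\tilde uT^{-1}\xi=\beta\xi$$
for some $\beta\in K(z)$. The left side is $\tilde s$-invariant, so $\beta(1/z)=\beta(z)$. The trace at $0$ gives $\beta(0)=x-b(0)$.

**The coefficients.** We have $\tilde u(qz)=T\eta/\eta$. By (11), this function has at most simple poles at $\pm1$ and $\pm1/q$, double poles at the marked points among $\pm q^{-1/2}$, and no other poles.

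It is a rational function of $y=z+1/(qz)$. So it equals a polynomial of degree at most 4 in $y$, divided by $\Delta(z)\Delta(1/(qz))$. Every polynomial of degree at most one in $y$ has the form $\ell(z)\ell(1/(qz))$ with $\deg\ell\le1$. Hence
$$\tilde u(qz)=A(z)A(1/(qz)),\qquad A=\ell_1\ell_2\ell_3\ell_4/\Delta .$$

At an unmarked point $\pm q^{-1/2}$, the function $A$ is regular. At a marked one it has a simple pole. There $A^{-1}T\tilde s$ is an involution preserving the lattice, and by (∗) it acts on the fibre as $\pm1$.

Replacing $A$ by $-A$ changes both signs. Replacing $\ell_1(z)$ by $q^{1/2}z\,\ell_1(1/(qz))$ changes only the sign at $-q^{-1/2}$. So we can make the signs $+1$.

Then $(T-A)\xi$ has no poles, except possibly simple ones at $\pm1$. The same is true of
$$(1+\tilde s)(T-A)\xi=\bigl(\beta-A(z)-A(1/z)\bigr)\xi .$$
A function invariant under $z\mapsto1/z$ cannot have a simple pole at $\pm1$. So $\beta-A(z)-A(1/z)$ is independent of $z$. Evaluation at $0$ shows that it equals $x-\gamma$ with $\gamma\in\mathbb C$. Thus $\tilde L\xi=x\xi$ with $\tilde L$ of type I. This proves Proposition 10. ∎

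We record one more property of this construction. Write $\xi=Q\psi$ and $h(x)\psi=P\xi$. Let $\tilde\iota$ be the involution $z\mapsto1/z,\ T\mapsto\tilde uT^{-1}$. Then
$$Q\lambda P\ \text{ is }\tilde\iota\text{-invariant for every }\lambda\in\mathbb C[z+1/z].\tag{12}$$
Indeed, $t^{-1}Q$ is $\iota$-invariant, so $Q\lambda P\xi=h(x)Q\lambda\psi$ is $\tilde s$-invariant.

## 7. The converse implications

### 7.1. The basic relation

Let $L$ have Askey–Wilson type, with a constant subtracted so that $b(0)=0$. Put $\kappa=u(0)$. Let $\lambda_0=z+1/z$ in type I and $\lambda_0=1/z$ in type II. Then
$$\Phi_1\cdot\lambda_0=0,\qquad\Phi_1=(y-x)\bigl(y^2-(q+q^{-1})xy+x^2+\kappa(q-q^{-1})^2\bigr).\tag{13}$$

In type I with generic $\pi$, the Askey–Wilson polynomials [AW] have eigenvalues $x(A(\infty)q^n)$, where $x(w)=w+\kappa/w$. Multiplication by $\lambda_0$ acts on them tridiagonally. So, in the original gauge, $\Phi_1\cdot\lambda_0$ kills all of them and must vanish. The identity is polynomial in the coefficients of $\pi$, so it always holds.

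In type II, direct expansion shows that the quadratic factor in (13) sends $\lambda_0$ to
$$(2-q-q^{-1})\bigl(\alpha_1L+(1+q)\mu_1\bigr),$$
which commutes with $L$.

### 7.2. Proof of (c)⇒(b)

We may take $Z=z$. Let $\tilde L$ have Askey–Wilson type, and let $P,Q$ be as in Lemma 5. We have $\tilde L^iQ\lambda P\tilde L^j=QL^i\lambda L^jP$. So it suffices to find a nonconstant $\lambda$ with $Q\lambda P\in\mathcal A(\tilde L)$. Each coefficient of $Q\lambda P$ is a fixed $\mathbb C(z)$-linear combination of the $\lambda(q^iz)$.

*Type II.* Linear combinations of $z^{-2}\tilde L$, $z^{-1}\tilde Lz^{-1}$ and $\tilde Lz^{-2}$ give $z^{-2}T$ and $z^{-2}\tilde uT^{-1}$. So for each $j\in\mathbb Z$, the algebra $\mathcal A(\tilde L)$ contains $\mathbb C[1/z]f_jT^j$ for some $f_j\ne0$. Any sufficiently divisible $\lambda\in\mathbb C[1/z]$ works.

*Type I.* By (13), Proposition 7 and Darboux invariance, $L$ is summable and bounded at both ends. We may assume that its coefficients are nonconstant. Pass to its primitive variable and apply Proposition 10. This reduces us to type II, or to a new $\tilde L$ of type I for which (12) holds.

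Write $\tilde L^j=\sum_ic_iT^i$, where $j\geq1$. Multiplying on both sides by powers of $\lambda_0$ shows that $\mathcal A(\tilde L)$ contains the $\tilde\iota$-invariant operators
$$\sum_iG\bigl(\lambda_0(z),\lambda_0(q^iz)\bigr)c_iT^i,\qquad G\in\mathbb C[X,Y].$$
The irreducible curves $(\lambda_0(z),\lambda_0(q^iz))$ are distinct for distinct $|i|$. Also, $\lambda_0(z)$ and $\lambda_0(q^jz)$ generate $\mathbb C[z^{\pm1}]$.

Let $G$ vanish on the curves with $|i|<j$. We obtain every invariant operator supported on $T^{\pm j}$ whose $T^j$-coefficient lies in a certain nonzero ideal of $\mathbb C[z^{\pm1}]$. The algebra also contains $\mathbb C[\lambda_0]$. By (12), any sufficiently divisible $\lambda\in\mathbb C[\lambda_0]$ works. ∎

### 7.3. Proof of (b)⇒(a)

By Lemma 6 and Proposition 9(ii), $L$ is bounded at an end, say $0$. Put $x(w)=w+b(0)+u(0)/w$. The functions $x(q^jw)$ are distinct. So $L\Psi=x\Psi$ has a unique solution of the form
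$$\Psi=\mathsf e\Bigl(1+\sum_{n\ge1}c_n(w)z^n\Bigr),\qquad c_n\in\mathbb C(w).$$
We call it the *Jost solution*.

The eigenvectors $S^j\Psi$ form a topological basis of $\mathsf e\,\mathbb C(w)((z))$. For a function $\lambda\in\mathcal A(L)$, expand $\lambda\Psi=\sum_jB_j(w)S^j\Psi$. The relation $\Phi\cdot\lambda=0$ gives $B_j\,\Phi(x(q^jw),x(w))=0$. So only finitely many $B_j$ are nonzero. This completes the proof of Theorem 1. ∎

By (4), when $b(0)=0$ and $u(0)=\kappa$, it also follows that
$$\text{every function in }\mathcal A(L)\text{ is killed by some }\Phi_r.\tag{14}$$

If $|q|\ne1$ and $u(0)\neq0$, the Jost series converges. Indeed, in terms of the Taylor coefficients of $b$ and $u$,
$$\bigl(x(q^nw)-x(w)\bigr)c_n=-\sum_{j=1}^n\bigl(b^{(j)}+u^{(j)}q^{j-n}/w\bigr)c_{n-j}.$$
The factor on the left grows like $\max(|q|^n,|q|^{-n})$, locally uniformly in $w$. So the $c_n$ grow at most geometrically. The sum is meromorphic in $w\in\mathbb C^*$, and the equation continues it meromorphically in $z$.

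**Remark.** Take $\pi=\prod_{i=1}^4(1-a_iz)$ with all $a_i\ne0$. The Askey–Wilson operator is a Darboux transform of a constant coefficient operator exactly when $d=0$ on every orbit. Necessity follows from Lemma 5, and sufficiency from §6.2 and Proposition 9(i). This condition says that the $a_i$ represent the four classes $\pm1,\pm q^{1/2}$ modulo $q^{\mathbb Z}$. So the pattern of parameters in [vDK] is the only one that gives solitons.

## 8. Matrices and orthogonal polynomials

In this section $x=w+\kappa/w$.

**Lemma 11.** *Let $\chi_n=w^n(1+\sum_{k\ge1}g_{n,k}w^{-k})$ be defined for all $n$, or for all large $n$. Suppose $J\chi=x\chi$ and $B\chi_n=\lambda_n\chi_n$, where $B\in\mathbb C((1/w))[S^{\pm1}]$ is nonscalar. Then, for all but finitely many $n$, the numbers $b_n,u_n,\lambda_n$ are values of rational functions at $q^n$. The resulting $L$ satisfies (b) and has $\omega=w$.*

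*Proof.* Write $B=\sum_iw^{-i}\beta_i(S)$ with Laurent polynomials $\beta_i$. Leading terms give $\beta_i=0$ for $i<0$, and $\lambda_n=\beta_0(q^n)$. They also show that a nonzero operator cannot kill infinitely many $\chi_n$. So $\beta_0$ is nonconstant. With $g_{n,0}=1$, the remaining terms give
$$\bigl(\beta_0(q^n)-\beta_0(q^{n-k})\bigr)g_{n,k}=\sum_{i=1}^k\beta_i(q^{n-k+i})\,g_{n,k-i}.\tag{15}$$
So each $g_{n,k}$ is rational in $q^n$ for almost all $n$. The same holds for
$$b_n=g_{n,1}-g_{n+1,1},\qquad u_n=\kappa+g_{n,2}-g_{n+1,2}-b_ng_{n,1}.$$
This also gives (5) with $\omega=w$. The $\chi_n$ are linearly independent, so computation (4) gives (b). ∎

By (6), this $L$ and all its Darboux transforms tend to $T+\kappa T^{-1}$ at every end where they are bounded.

**Proof of Theorem 2.** By (4) and linear independence, $\Phi_r\cdot\lambda=0$ as a matrix identity, for some $r$. Define $\chi_0=1$ and
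$$\frac{\chi_{n+1}}{\chi_n}=x-b_n-\frac{u_n}{x-b_{n-1}-\cdots}.$$
Then $J\chi=x\chi$ and $\Phi_r(J,x)\lambda\chi=0$. So $\lambda\chi$ is a sum of eigenvectors $\chi^{(j)}$ of $J$, with eigenvalues $x(q^jw)$.

Each $\chi^{(j)}$ is a polynomial in $J$ over $\mathbb C(w)$ applied to $\lambda\chi$. Hence $\chi_n^{(j)}=O(w^{n+C})$, with $C$ independent of $n$. The Casoratian of $\chi^{(j)}$ and $S^j\chi$ changes with $n$ only by nonzero constant factors. Letting $n\to-\infty$ shows that it vanishes. So $\chi^{(j)}\in\mathbb C((1/w))S^j\chi$. Now apply Lemma 11 and Theorem 1.

Conversely, write the convergent Jost solution as $\mathsf e\,\varphi(z,w)$, and put $\Psi_n=w^n\varphi(q^n,w)$. Both eigenvalue equations hold. A linear relation among the $\Psi_n$ would give a nontrivial relation between $\Psi_0$ and $\Psi_1$ over $\mathbb C[x]$. The solutions $\Psi(w)$ and $\Psi(1/w)$ would then be proportional, contradicting their asymptotics $w^{\pm n}$. ∎

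**Lemma 12.** *Let monic polynomials $y_n$ of consecutive degrees satisfy $Jy=xy$ and $By_n=\lambda_ny_n$ for large $n$, with $B\in\mathbb C(w)[S^{\pm1}]$. If consecutive $y_n$ are coprime, then $B$ preserves $\mathbb C[x]$ and does not raise degrees.*

*Proof.* The statement on degrees follows as in Lemma 11. If $\kappa\ne0$, then $B$ and its conjugate under $w\mapsto\kappa/w$ agree on all $y_n$, so they are equal. Thus $B$ preserves $\mathbb C(x)$. For a sufficiently divisible polynomial $f$, it maps $f\mathbb C[x]$ into $\mathbb C[x]$.

The images of $\operatorname{span}\{y_n:n\ge N\}$ in $\mathbb C[x]/(f)$ stabilize as $N$ grows. By the recurrence, the limit is an ideal. By coprimality, it is the whole ring. So the $y_n$ and $f\mathbb C[x]$ together span $\mathbb C[x]$. ∎

**Proof of Theorem 3.** In (i), Lemma 11 provides the operator $L$. In (ii), write (1) as $hp=Py$, where $\tilde Ly=xy$. Then $JP=P\tilde L$ for large $n$. Comparing the two highest coefficients and the lowest one shows that $b_n,u_n$ are rational in $q^{kn}$. So $L$ is a Darboux transform of $\tilde L$. In both parts, $L$ satisfies (b) and $\omega=w$.

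Consider sequences in $\mathbb C(w)$, modulo those that vanish for large $n$. They form a vector space over $\mathbb C(z,w)$, with $z=q^n$, on which $T$ and $S$ act. Let $N=\mathbb C(z,w)[T^{\pm1}]p$.

**Case 1: $\kappa=0$, or $L$ is not a Darboux transform of $T+\kappa T^{-1}$.** By Lemma 4, $N\cong M\otimes\mathbb C(w)$ is irreducible. We need two facts.

*Fact A.* If $Bp=\lambda p$ and $B_j\ne0$, then $S^jN=N$.

Indeed, a polynomial in $L$ isolates the term $B_jS^jp$ in $\lambda p$. So $S^jN\subset N$, and the dimensions are equal.

*Fact B.* If $S^jN=N$, then the eigenspace of $L$ in $N$ for $x(q^jw)$ is $\mathbb C(w)S^jp$.

It suffices to take $j=0$. An eigenvector defines an endomorphism of $N$. This endomorphism acts by a scalar on the one-dimensional space of homomorphisms spanned by the Jost solution. After subtracting that scalar it is not surjective, so it is zero.

Both facts also hold for a Darboux transform $\tilde L$ and a generator $y$ of $N$ with $\tilde Ly=xy$.

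For (i), replace $q$ by a power so that the indices $j$ with $B_j\ne0$ generate $\mathbb Z$. By Fact A, $SN=N$. Theorem 1 gives $\tilde LQ=QL$, with $\tilde L$ of Askey–Wilson type in a variable $cz^k$. The top coefficient of $Q$ is constant, so we may take $y=Qp$ monic.

By (13), $\lambda_0y$ is a sum of three eigenvectors of $\tilde L$ in $N$. By Fact B, they are rational multiples of $S^ky$, $y$ and $S^{-k}y$. Divide $y$ by $\gcd(y_n,y_{n+1})$, which is independent of $n$ for large $n$. By Lemma 12, the result is $q^k$-classical. Lemma 5 gives (1), with the common divisor absorbed into $P$ as a polynomial in $\tilde L$.

For (ii), replace $q$ by $q^k$. Fact A, applied to $y$, gives $SN=N$. Take a nonconstant function $\lambda\in\mathcal A(L)$. By (14) and Fact B, $Bp_n=\lambda(q^n)p_n$ for large $n$, with $B\in\mathbb C(w)[S^{\pm1}]$.

By Lemma 12, $B$ preserves the span of the finitely many remaining $p_n$. Let $f$ be its characteristic polynomial on that span. Then every $p_n$ is an eigenfunction of $f(B)$.

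**Case 2: $\kappa\neq0$ and $L$ is a Darboux transform of $T+\kappa T^{-1}$.** Applying the intertwiner to $w^n$ and $(\kappa/w)^n$ gives a basis of solutions. Since $p$ is invariant under $w\mapsto\kappa/w$, we get (2). Moreover, $h(x)\varphi$ is a Laurent polynomial in $w$ for some $h\neq0$. So (1) holds with the Chebyshev polynomials $y_n=w^n+(\kappa/w)^n$. It remains to prove the criterion.

The sequences $w^n$ and $(\kappa/w)^n$ are independent over $\mathbb C(z,w)$. Put $\varphi^*(z,w)=\varphi(z,\kappa/w)$. The equation $Bp=\lambda p$ is therefore equivalent to the pair
$$\sum_iB_iz^i\varphi(z,q^iw)=\lambda\varphi,\qquad\sum_iB_iz^{-i}\varphi^*(z,q^iw)=\lambda\varphi^*.\tag{16}$$

Suppose (16) holds. As $w\to\infty$, we have $\varphi\to1$ and $\varphi^*\sim t(z)w^{-j}$ for some $t$ and $j$. Leading terms give $\lambda(q^{-j}/z)=\lambda(z)$. Uniqueness in the recursion (15) then gives
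$$\varphi^*=t(z)\,w^{-j}\varphi(q^{-j}/z,w).$$

Conversely, assume this identity. The algebra $\mathcal A(T+\kappa T^{-1})$ contains $z^{\pm1}$ and $T^{\pm1}$. By §7.2, $\mathcal A(L)$ therefore contains a nonzero ideal of $\mathbb C[z^{\pm1}]$. Choose a nonconstant $\lambda$ in this ideal that is invariant under $z\mapsto q^{-j}/z$.

Since $\varphi\mathsf e$ is a $\mathbb C(w)$-multiple of the Jost solution, §7.3 gives the first equation of (16). The assumed identity gives the second. Finally, replace $B$ by $f(B)$ as in Case 1. ∎
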